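# The one-dimensional self-repelling Brownian polymer has exponent 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** The one-dimensional self-repelling Brownian polymer is conjectured to have mean square displacement of order $t^{4/3}$. The best known bounds, in the stationary regime, were $t^{5/4}$ and $t^{3/2}$. We prove that it is $t^{4/3+o(1)}$ for every smooth, rapidly decaying, positive definite interaction with positive integral. We also prove that the maximal displacement is almost surely $t^{2/3+o(1)}$. The upper bound comes from comparing the polymer with an auxiliary one, which is solved by the white-noise approach to Ray–Knight theorems of Aïdékon, Hu and Shi.

## 1. The problem and the results

Let $\hat b\ge0$ be an even function with $\int|p|^k\hat b(p)\,dp<\infty$ for all $k\ge0$. Put
$$\mu(dp)=\hat b(p)\frac{dp}{2\pi},\qquad b(x)=\int e^{ipx}\mu(dp).$$
Let $B$ be a Brownian motion, and let $\omega$ be an independent centred stationary Gaussian field with covariance $b$. The self-repelling Brownian polymer is the solution of
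$$X_t=B_t-\int_0^t\Big(\omega(X_s)+\int_0^s b'(X_s-X_r)\,dr\Big)ds. \tag{1.1}$$
Write $E(t)=\mathbb E X_t^2$.

The model goes back to [APP, NRW, DR]. Tarrès, Tóth and Valkó [TTV] showed that this choice of $\omega$ makes the environment seen from the particle stationary. In the locally self-repelling case $\hat b(0)>0$, Tóth and Werner [TW] conjectured that $X_t$ scales like $t^{2/3}$. More generally, Conjecture 2 of [TTV] states that $E(t)\asymp t^{4/(3+\alpha)}$ when $\hat b(p)\asymp|p|^\alpha$ near $0$ and $-1<\alpha<1$.

**Best previous results.** Theorem 3 and Lemma 1 of [TTV] give
$$t^{(5-2\alpha+\alpha^2)/4}\lesssim E(t)\lesssim t^{(3-\alpha)/2},$$
with the lower bound in the sense of Laplace transforms. For $\alpha=0$ this reads $t^{5/4}\lesssim E(t)\lesssim t^{3/2}$. Giles and Gräfner [GG] extended these bounds to singular kernels and record them as the best known. I know of no later improvement.

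The exponent $2/3$ is known for special lattice walks whose local time is Markov in space [T, TV]. There are now functional limit theorems for walks with that structure [KP, KMMP]. The kernel $b$ in (1.1) destroys this Markov property.

**Theorem 1.** *Suppose that $\hat b$ is $C^\infty$ near $0$ and $\hat b(0)>0$. Then, as $t\to\infty$,*
$$E(t)=t^{4/3+o(1)},\qquad\text{and almost surely}\qquad \max_{s\le t}|X_s|=t^{2/3+o(1)}.$$
*If moreover $\hat b$ is real analytic near $0$, then for large $t$,*
$$c\,t^{4/3}(\log t)^{-9}\le E(t)\le C\,t^{4/3}(\log t)^{18}.$$

The first hypothesis holds if $b$ decays faster than every power and $\int b>0$. Analyticity holds if $b$ decays exponentially, for instance if it is Gaussian or compactly supported.

**Theorem 2.** *Suppose that $-1<\alpha<1$ and $\liminf_{p\to0}|p|^{-\alpha}\hat b(p)>0$. Then for large $t$,*
$$\frac1t\int_0^tE(s)\,ds\ge c\,t^{4/(3+\alpha)}.$$
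*Consequently $\int_0^\infty e^{-\lambda t}E(t)\,dt\ge c\lambda^{-1-4/(3+\alpha)}$ for small $\lambda$.*

Theorem 1 establishes the conjectured exponent. Theorem 2 proves the lower half of the conjecture of [TTV], in averaged form, for every $\alpha$ and with no logarithmic loss. We do not remove the subpolynomial factors in Theorem 1 or prove convergence in law. As in [TTV], the environment is the stationary one.

**Method.** Aïdékon, Hu and Shi [AHS] attach each increment of the driving Brownian motion to the point (local time, position) of the half-plane. Disjoint spatial strips then carry independent noise, and Tanaka's formula becomes an evolution equation for local time in the space variable. In Section 4 we apply this idea to a polymer whose drift in each unit cell depends only on that cell's strip. This gives the upper bound $t^{4/3}$ for that polymer.

Sections 5 and 6 transfer the bound to (1.1). Comparing resolvents with a solvable model is an idea used by Quastel and Valkó [QV] for exclusion processes. The difficulty here is that the Dirichlet form controls only translations of the environment. We overcome it with a hypoelliptic Poincaré inequality, in the spirit of [AAMN].

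The lower bound, in Section 3, uses only stationarity and the identity describing how the path changes the environment.

## 2. Polymers indexed by curves

### 2.1 The dynamics

Let $H$ be a real separable Hilbert space with product $(\cdot,\cdot)$ and norm $|\cdot|$. Let $\xi=(\xi(h))_{h\in H}$ be the isonormal Gaussian process, realised on its space of coordinates $(\Omega,\gamma)$. For $k\in H$, the shift $\xi+k$ is $h\mapsto\xi(h)+(k,h)$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm of $L^2(\gamma)$, and $\|\cdot\|_4$ for the $L^4$ norm.

Fix an orthogonal operator $S$ on $H$. Let $T$ be the unitary operator on $L^2(\gamma)$ induced by $\xi(h)\mapsto\xi(Sh)$. A *curve* is a smooth map $\Psi:\mathbb R\to H$ with $\Psi_{x+1}=S\Psi_x$. Its polymer $Z_t=(X_t,\xi_t)$ is defined by
$$dX_t=dB_t-\xi_t(\Psi_{X_t})\,dt,\qquad \xi_t=\xi-\int_0^t\Psi'_{X_s}\,ds. \tag{2.1}$$
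The field $x\mapsto\xi(\Psi_x)$ has a smooth version of sublinear growth, and the memory term in the drift is $O(t)$. So (2.1) has a unique global solution for each continuous path $B$. Replacing $\Psi$ by $-\Psi$ amounts to replacing $\xi$ by $-\xi$.

Equation (1.1) is the case
$$H=\{h\in L^2(\mu;\mathbb C):h(-p)=\overline{h(p)}\},\qquad \Psi_x(p)=e^{ipx},\qquad Sh(p)=e^{ip}h(p), \tag{2.2}$$
because $(\Psi_x,\Psi_y)=b(x-y)$. In this case the law of $X-X_0$ does not depend on $X_0$.

**Lemma 3.** *For each fixed $B$ and $t$, the map $Z_0\mapsto Z_t$ preserves $dx\otimes\gamma$. Its inverse is the time-$t$ map of the curve $-\Psi$, driven by $\tilde B_s=B_{t-s}-B_t$.*

*Proof.* The second claim follows by reversing time in (2.1).

Suppose first that $\Psi$ takes values in a finite-dimensional space. Then $(X-B,\xi)$ solves an ODE with vector field $(-\xi(\Psi_x),-\Psi'_x)$, evaluated at $x=X_t$. Its divergence with respect to $dx\otimes\gamma$ is $-\xi(\Psi'_x)+\xi(\Psi'_x)=0$, so Liouville's theorem applies. This step does not use $S$.

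In general, project $\Psi$ on the first $k$ basis vectors. The projected curves converge in $C^2_{\rm loc}$. Along a subsequence, the corresponding Gaussian fields converge almost surely in $C^1_{\rm loc}$. By Gronwall's lemma the solutions converge. Fatou's lemma, applied to nonnegative continuous functions, shows that the image of $dx\otimes\gamma$ is at most $dx\otimes\gamma$. The same holds for the inverse map, so there is equality. ∎

The dynamics commutes with $(x,\xi)\mapsto(x-1,\xi\circ S)$. Unless stated otherwise, $Z_0$ has law $dx\otimes\gamma$ on $[0,1)\times\Omega$. By Lemma 3, $Z$ is then stationary modulo this symmetry.

Functions on the quotient are maps $F:\mathbb R\to L^2(\gamma)$ with $F(x+1)=TF(x)$. They form a Hilbert space $\mathcal H$ with product
$$\langle F,G\rangle_{\mathcal H}=\int_0^1\langle F(x),G(x)\rangle\,dx.$$
Let $P_t$ be the semigroup of $Z$ on $\mathcal H$. By Lemma 3, $P_t^*$ is the semigroup of $-\Psi$.

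### 2.2 Gaussian calculus

We use standard facts from [J]. Let $D_h$ be the derivative in direction $h$, and let $\delta_h=\xi(h)-D_h$ be its adjoint. Let $\Pi_k$ be the projection on the sum $\mathcal P_k$ of the Wiener chaoses of order at most $k$. On $\mathcal P_k$ the operators $D_h$ and $\delta_h$ have norm at most $C_k|h|$, and
$$\langle\delta_gF,\delta_hG\rangle=(g,h)\langle F,G\rangle+\langle D_hF,D_gG\rangle. \tag{2.3}$$

Let $\mathbb D$ be the set of $G\in L^2(\gamma)$ with
$$[G]:=\sup_k\sup_{|h|\le1}\|D_h\Pi_kG\|<\infty.$$
For such $G$, the functions $D_h\Pi_kG$ converge in $L^2$ to a limit $D_hG$. By (2.3), also $\xi(h)\Pi_kG\to\xi(h)G$ in $L^2$. Define the linear interpolation
$$\mathcal IG(x)=\sum_{j\in\mathbb Z}(1-|x-j|)^+\,T^jG,\qquad \mathcal IG\in\mathcal H.$$

With $\partial=\partial_x$, put
$$\mathcal A_\Psi F=\xi(\Psi_x)\,\partial F+D_{\Psi'_x}F=\delta_{\Psi_x}\partial F+\partial(D_{\Psi_x}F). \tag{2.4}$$

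Throughout, $0<\lambda\le1/e$. Splitting according to whether $|\xi(h)|\le5|h|\sqrt{\log(1/\lambda)}$ and using Hölder's inequality gives
$$\|\xi(h)F\|\le C|h|\Big(\sqrt{\log(1/\lambda)}\,\|F\|+\lambda^2\|F\|_4\Big). \tag{2.5}$$

### 2.3 The resolvent

Define
$$\varphi(x)=\xi(\Psi_x),\qquad u=\int_0^\infty e^{-\lambda t}P_t\varphi\,dt,\qquad U=\int_0^1u(x)\,dx,$$
and let $\mathcal E=\mathcal E_\Psi(\lambda)=\langle\varphi,u\rangle_{\mathcal H}$. Note that $\mathcal E_{-\Psi}=\mathcal E_\Psi$.

**Lemma 4.** *The following hold, with constants depending only on $\sup_x|\Psi_x|$.*

*(a) We have $u\in H^1_{\rm loc}(\mathbb R;L^2(\gamma))$ and $\lambda\|u\|_{\mathcal H}^2+\frac12\|\partial u\|_{\mathcal H}^2\le\mathcal E$.*

*(b) If $F:\mathbb R\to\mathcal P_k$ is Lipschitz with compact support, then*
$$\int\Big(\lambda\langle F,u\rangle+\tfrac12\langle\partial F,\partial u\rangle-\langle\mathcal A_\Psi F,u\rangle\Big)dx=\int\langle F,\varphi\rangle\,dx. \tag{2.6}$$
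*The same identity, with integrals over $[0,1]$, holds for $F=\mathcal IG$ with $G\in\mathbb D$.*

*(c) For $t\ge e$ we have $\mathbb E(X_t-X_0)^2\le Ct\,(1+\mathcal E_\Psi(1/t))$. Conversely,*
$$\mathcal E_\Psi(\lambda)\le\lambda^2\int_0^\infty e^{-\lambda t}\big(t+\mathbb E(X_t-X_0)^2\big)dt.$$

*(d) We have $\int_0^1\|u(x)\|_4^4\,dx\le C\lambda^{-4}$, $\|U\|_4\le C\lambda^{-1}$ and $[U]\le C\lambda^{-3/2}$.*

*Proof.* Let $\mathcal C$ be the span of the functions $\sum_jf(x-j)T^jG$, with $f\in C_c^\infty$ and $G$ a polynomial. It is dense in $\mathcal H$. By Itô's formula, $P_t$ and $P_t^*$ are strongly continuous, and their generators $\mathcal L$ and $\mathcal L^*$ act on $\mathcal C$ as $\frac12\partial^2-\mathcal A_\Psi$ and $\frac12\partial^2+\mathcal A_\Psi$. Also $\mathcal Lu=\lambda u-\varphi$.

(a) Put $w_t(z)=\mathbb E_z[B_tu(Z_t)]$. The variables $1$ and $B_t/\sqrt t$ are orthonormal, so $(P_tu)^2+w_t^2/t\le P_t(u^2)$. Hence
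$$\limsup_{t\downarrow0}\|w_t/t\|_{\mathcal H}^2\le-2\langle u,\mathcal Lu\rangle_{\mathcal H}=2\big(\mathcal E-\lambda\|u\|_{\mathcal H}^2\big).$$
For $F\in\mathcal C$, Lemma 3 gives $\langle F,w_t\rangle_{\mathcal H}=-\mathbb E[u(\tilde Z_0)\tilde B_tF(\tilde Z_t)]$, where $\tilde Z$ is the polymer of $-\Psi$. By Itô's formula,
$$t^{-1}\mathbb E_\cdot[\tilde B_tF(\tilde Z_t)]=t^{-1}\int_0^tP_s^*\partial F\,ds+O(\sqrt t)\longrightarrow\partial F\quad\text{in }\mathcal H.$$
Thus $\langle\partial F,u\rangle_{\mathcal H}^2\le2(\mathcal E-\lambda\|u\|_{\mathcal H}^2)\|F\|_{\mathcal H}^2$, and the Riesz representation theorem gives (a).

(b) For $F\in\mathcal C$ we have $\langle(\lambda-\mathcal L^*)F,u\rangle_{\mathcal H}=\langle F,\varphi\rangle_{\mathcal H}$. Unfolding the sum over $j$ gives (2.6) for $F=f(x)G$. Density in $H^1(\mathbb R;\mathcal P_k)$ gives the first claim. For the second, take $F=(1-|x|)^+\Pi_kG$, fold back to $[0,1]$, and let $k\to\infty$.

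(c) We have $X_t-X_0=B_t-J_t$ with $J_t=\int_0^t\varphi(Z_s)\,ds$. Write
$$J_t=u(Z_0)-u(Z_t)+\lambda\int_0^tu(Z_s)\,ds+\mathsf M_t.$$
Here $\mathsf M$ is a martingale with stationary increments, and $\mathbb E\mathsf M_t^2=-2t\langle u,\mathcal Lu\rangle_{\mathcal H}\le2t\mathcal E$. Take $\lambda=1/t$ and use (a) to get the first bound. The second follows from the identity $\mathcal E=\frac{\lambda^2}2\int_0^\infty e^{-\lambda t}\,\mathbb EJ_t^2\,dt$, which holds by stationarity.

(d) The $L^4$ bounds follow from stationarity and Jensen's inequality. Next,
$$u(z)=-\lambda\int_0^\infty e^{-\lambda t}\,\mathbb E_z(X_t-X_0)\,dt.$$
Let $|h|=1$. Replacing $\xi$ by $\xi+sh$ adds the bounded drift $-s(h,\Psi_{X_t})$ to the equation for $X$. The Girsanov density on $[0,t]$ has variance at most $e^{Cs^2t}-1$. By Cauchy–Schwarz, for small $s>0$,
$$\|U(\cdot+sh)-U\|\le\lambda\int_0^\infty e^{-\lambda t}\big(e^{Cs^2t}-1\big)^{1/2}(\sqrt t+Ct)\,dt\le Cs\lambda^{-3/2}.$$
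Differentiating the Cameron–Martin formula at $s=0$ gives $|\langle U,\delta_hF\rangle|\le C\lambda^{-3/2}\|F\|$ for polynomials $F$. This is the bound on $[U]$. ∎

## 3. The lower bound

Work in the setting (2.2), with $X_0=0$. For $R\ge1$ let
$$h_y(p)=-ip\,e^{ipy}\,\mathbf 1_{\{|p|\le1/R\}},\qquad m_R=|h_0|^2=\int_{|p|\le1/R}p^2\,\mu(dp).$$
Under the hypothesis of Theorem 2, $m_R\ge cR^{-3-\alpha}$.

Fix $t$ and set $V(y)=\xi_t(h_{X_t+y})$. By Lemma 3 and translation invariance, $V$ has the law of the smooth centred stationary Gaussian process $y\mapsto\xi(h_y)$. In particular $\mathbb EV'(0)^2\le m_R/R^2$. Let
$$V^*=\sup_{y\ne0}\frac{|V(y)-V(0)|}{|y|}.$$
The $L^2$ maximal ergodic inequality, applied to $V'$ on each half-line, gives $\mathbb E(V^*)^2\le16m_R/R^2$.

By (2.1),
$$V(-X_t)=\xi_t(h_0)=\xi(h_0)+\int_0^t\int_{|p|\le1/R}p^2\cos(pX_s)\,\mu(dp)\,ds.$$
Since $\cos a\ge1-a^2/2$, it follows that
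$$m_R\int_0^t\Big(1-\frac{X_s^2}{2R^2}\Big)ds\le V(0)-\xi(h_0)+|X_t|\,V^*. \tag{3.1}$$

**Proof of Theorem 2.** Let $\bar E(t)=t^{-1}\int_0^tE(s)\,ds$, and take $R^2=1+\bar E(t)$. Taking expectations in (3.1) gives $m_Rt/2\le4\sqrt{E(t)\,m_R}/R$. Therefore
$$E(t)\ge\frac{t^2R^2m_R}{64}\ge c\,t^2\big(1+\bar E(t)\big)^{-(1+\alpha)/2}. \tag{3.2}$$
For $s\in[t/2,t]$ we have $\bar E(s)\le2\bar E(t)$. Integrating (3.2) over this interval gives $(1+\bar E(t))^{(3+\alpha)/2}\ge ct^2$, which is the first claim. The Laplace bound follows by restricting the integral to $t\le1/\lambda$. ∎

On the event $\max_{s\le t}|X_s|\le R$, inequality (3.1) gives $m_Rt/2\le|V(0)|+|\xi(h_0)|+RV^*$. The right side has $L^2$ norm at most $6\sqrt{m_R}$. Chebyshev's inequality yields
$$\mathbb P\Big(\max_{s\le t}|X_s|\le R\Big)\le C\,R^{3+\alpha}/t^2. \tag{3.3}$$

## 4. A polymer with a Ray–Knight structure

Fix $\beta>0$ and an orthonormal family $(e_j)_{j\in\mathbb Z}$ with $Se_j=e_{j+1}$. For $0<\varepsilon<1/4$, let $\rho_\varepsilon$ be a smooth probability density supported in $[-\varepsilon,\varepsilon]$. Set
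$$\chi=\mathbf 1_{[0,1]}*\rho_\varepsilon,\qquad \Phi^\varepsilon_x=\beta\sum_j\chi(x-j)\,e_j. \tag{4.1}$$
Then $\sum_j\chi(x-j)=1$, $\int|\chi'|\le2$ and $|\Phi^\varepsilon_x|\le\beta$. Moreover $\Phi^\varepsilon_x=\beta e_j$ on $[j+\frac14,j+\frac34]$.

**Proposition 5.** $\displaystyle\limsup_{\varepsilon\to0}\mathcal E_{\Phi^\varepsilon}(\lambda)\le C\lambda^{-1/3}$, *where $C$ depends only on $\beta$.*

The proof occupies the rest of this section. We write $Y$ for the position of the auxiliary polymer.

### 4.1 The limit $\varepsilon\to0$

Under a reference law $\mathbb Q$ on the canonical space, let $Y$ be a Brownian motion started uniformly in $[0,1]$ and independent of $\xi$. Let $L(t,x)$ be its jointly continuous occupation density. Up to time $t$, the law of the $\Phi^\varepsilon$-polymer has density
$$\exp\Big(-\int_0^ta^\varepsilon_s\,dY_s-\frac12\int_0^t(a^\varepsilon_s)^2ds\Big),$$
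where
$$a^\varepsilon_t=\beta\sum_j\chi(Y_t-j)\Big(\xi(e_j)-\beta\int\chi'(x-j)L(t,x)\,dx\Big).$$
We have $\chi'=\rho_\varepsilon-\rho_\varepsilon(\cdot-1)$. So $a^\varepsilon$ converges almost surely in $L^2[0,t]$ to $s\mapsto\beta\zeta_{\lfloor Y_s\rfloor}(s)$, where
$$\zeta_j(t)=\xi(e_j)+\beta\big(L(t,j+1)-L(t,j)\big). \tag{4.2}$$

The densities therefore converge in probability. By stationarity their entropies are at most $\beta^2t/2$. They are thus uniformly integrable and converge in $L^1(\mathbb Q)$. The limit defines a law, locally equivalent to $\mathbb Q$, under which
$$dY_t=dB_t-\beta\,\zeta_{\lfloor Y_t\rfloor}(t)\,dt. \tag{4.3}$$

By stationarity, the $L^4$ norm of $Y_t-Y_0$ is at most $C(\sqrt t+t)$, uniformly in $\varepsilon$. So second moments converge. By Lemma 4(c) and dominated convergence, it suffices to prove that the process (4.3) satisfies
$$\mathbb E(Y_t-Y_0)^2\le C(1+t)^{4/3}. \tag{4.4}$$

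### 4.2 One cell

For a continuous path $w$ with $w_0=0$, consider
$$y_s=y_0+w_s-\beta\int_0^sz_r\,dr+\tfrac12(\ell^0_s-\ell^1_s),\qquad z_s=z_0+\beta(\ell^1_s-\ell^0_s). \tag{4.5}$$
Here $y_s\in[0,1]$, and $\ell^i$ is continuous, nondecreasing, starts at $0$ and grows only when $y=i$.

The Skorokhod map on $[0,1]$ is Lipschitz in the uniform norm [KLRS]. So $\ell^0-\ell^1$ is a Lipschitz functional of $y_0+w-\beta\int z$. Picard iteration gives a unique solution, with $(y,z)$ depending continuously on $(y_0,z_0,w)$. When $w$ is a Brownian motion, $(y,z)$ is a strong Markov process: reflected Brownian motion with inert drift, of the kind introduced by Knight [K].

Let $\gamma_1$ be the standard normal law. The measure $dy\otimes\gamma_1$ is invariant for $(y,z)$. This is known (see [W, BBCH]), and it also follows from the above. Take $H=\mathbb R$, $S=-1$ and the curve $\beta\sum_j(-1)^j\chi(x-j)$, with $Y_0$ uniform on $[0,2]$. By Lemma 3, $(Y_t\bmod2,\xi_t)$ is stationary. The argument of §4.1 gives a limit in total variation, in which
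$$dY_t=dB_t-\beta(-1)^{\lfloor Y_t\rfloor}\xi_t\,dt,\qquad \xi_t=\xi_0-2\beta\sum_j(-1)^jL(t,j).$$
By Tanaka's formula, $(\operatorname{dist}(Y_t,2\mathbb Z),\xi_t)$ solves (4.5).

Define
$$\sigma(a)=\inf\{s:\ell^0_s>a\},\qquad \Lambda(a)=\ell^1_{\sigma(a)}.$$

**Lemma 6.** *Start from $y_0=0$ and $z_0\sim\gamma_1$. Then $\sigma(a)<\infty$ and $\sigma(0)=\Lambda(0)=0$ almost surely. Moreover:*

1. *$\mathbb E\Lambda(a)=a$ and $\mathbb E(\Lambda(a)-a)^4\le C$ for all $a\ge0$.*
2. *$\mathbb P(\Lambda(a)=0)\ge c$ for $a\le1$, and $\operatorname{Var}\Lambda(a)\ge c$ for $a\ge1$.*
3. *The variables $\sigma(r+1)-\sigma(r)$, $r=0,1,\dots$, are positive and identically distributed.*

*Proof.* We first show that $\gamma_1$ is invariant for $\hat z(a)=z_{\sigma(a)}$. For this step, start $(y,z)$ from $dy\otimes\gamma_1$. Apply Itô's formula to $y(1-y)^2g(z)$, with $g\in C_c^1$, and take expectations. This gives
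$$\mathbb E\int_0^tg(z_s)\,d\ell^0_s=t\,\gamma_1(g),$$
and the identity extends to bounded Borel $g$.

Interpret $g(\hat z(a))$ as $0$ if $\sigma(a)=\infty$, and put $\mathsf p_ag(z)=\mathbb E_{(0,z)}g(\hat z(a))$. A time change and the strong Markov property give
$$t\,\gamma_1(g)=\mathbb E\int_0^{\ell^0_t}g(\hat z(r))\,dr,\qquad t\,\gamma_1(\mathsf p_ag)=\mathbb E\int_0^{\ell^0_t}g(\hat z(r+a))\,dr.$$
These differ by at most $2a\sup|g|$. Letting $t\to\infty$ shows that $\gamma_1\mathsf p_a=\gamma_1$. Taking $g=1$ shows that $\sigma(a)<\infty$ under the initial law of the lemma.

Now use that initial law. We have $\sigma(0)=0$, because $w_s-\beta z_0s$ takes negative values at arbitrarily small times. So $\hat z$ is a stationary Markov process with $\hat z(0)=z_0$, which gives (3). Also
$$\beta(\Lambda(a)-a)=\hat z(a)-\hat z(0)$$
is a difference of two standard normal variables, which gives (1).

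Fix $z_0$. For $w_s=-\varkappa s$ with $\varkappa$ large, the solution has $y\equiv0$ and $\ell^0_1>1$. By continuity in $w$ and the full support of Wiener measure, $\mathbb P(\Lambda(1)=0\mid z_0)>0$. Since $\Lambda$ is nondecreasing, the first part of (2) follows.

As $\mathbb E\Lambda(1)=1$, it also follows that $\Lambda(1)$ is not a function of $z_0$. For $a\ge1$, condition on the past at time $\sigma(a-1)$ and use stationarity:
$$\operatorname{Var}\Lambda(a)\ge\mathbb E\operatorname{Var}(\Lambda(1)\mid z_0)>0.\qquad∎$$

### 4.3 Independent strips

Return to (4.3). Following [AHS], attach $dB_t$ to the point $(L(t,Y_t),Y_t)$. The noise collected in the strip $\mathbb R_+\times(j,j+1)$, and its quadratic variation, are
$$W^j_t=\int_0^t\mathbf 1_{\{j<Y_s<j+1\}}\,dB_s,\qquad A^j_t=\int_j^{j+1}L(t,x)\,dx.$$
These martingales are orthogonal. Apply Knight's theorem [RY, §V.1] conditionally on $(Y_0,\xi)$. On an enlarged space, $W^j_t=w^j(A^j_t)$, where the $w^j$ are independent Brownian motions, independent of $(Y_0,\xi)$.

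Let $Y^j_t=(Y_t-j)^+-(Y_t-j-1)^+$. Tanaka's formula reads
$$Y^j_t=Y^j_0+W^j_t-\beta\int_0^t\zeta_j(s)\,dA^j_s+\tfrac12L(t,j)-\tfrac12L(t,j+1).$$
The processes $Y^j$, $\zeta_j$, $L(\cdot,j)$ and $L(\cdot,j+1)$ are constant on every interval on which $A^j$ is constant. In the clock $A^j$ they solve (4.5), driven by $w^j$, with $z_0=\xi(e_j)$. For $j\ge1$ they start from $y_0=0$.

By uniqueness for (4.5), the cells $j\ge1$ are therefore described by independent copies $(\sigma_j,\Lambda_j)$ of the pair in Lemma 6. For all $t$ and $a$,
$$L(t,j)\le a\ \Rightarrow\ L(t,j+1)\le\Lambda_j(a),\qquad\quad L(t,j)>a\ \Rightarrow\ A^j_t\ge\sigma_j(a). \tag{4.6}$$

### 4.4 Proof of (4.4)

Fix $t\ge1$ and positive integers $k,q,m$. Define the Ray–Knight chain
$$a_0=2q,\qquad a_{i+1}=\Lambda_{k+i}(a_i).$$
By Lemma 6 it is a nonnegative martingale, absorbed at $0$, whose increments have bounded fourth moments. Let
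$$\mathsf G_k=\Big\{a_m=0,\ \ \sum_{i<m}\sigma_{k+i}(a_i)>t\Big\}.$$
This event depends only on the cells $k,\dots,k+m-1$.

On $\mathsf G_k$ we have $\max_{s\le t}Y_s\le k+m$. Otherwise, by local equivalence with Brownian motion, $L(t,k+m)>0=a_m$. Backward induction using (4.6) would then give $L(t,k+i)>a_i$ for all $i\le m$. Hence $t\ge\sum_{i<m}A_t^{k+i}\ge\sum_{i<m}\sigma_{k+i}(a_i)$, a contradiction.

We now choose $q$ and $m$ so that $\mathbb P(\mathsf G_k)\ge1/2$. Each of the following four events has probability at most $1/8$.

* **The chain reaches $[16q,\infty)$.** This follows from the maximal inequality.

* **The exit time $\tau$ from $(0,16q)$ exceeds $m$,** where $m=C_1q^2$ and $C_1$ is a large integer. Indeed, $a_{\tau\wedge m}\le16q+\max_{i<m}|a_{i+1}-a_i|$, so $\mathbb Ea_{\tau\wedge m}^2\le C(q^2+\sqrt m)$. By Lemma 6(2), the expected number of $i<\tau\wedge m$ with $a_i\ge1$ is at most $C\,\mathbb Ea^2_{\tau\wedge m}$. The expected number with $0<a_i<1$ is at most $C$. Thus $\mathbb P(\tau>m)\le C(q^2+\sqrt m)/m$.

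* **The chain falls below $q$ within $d=\lfloor c_1q^2\rfloor$ steps,** where $c_1$ is small. Doob's inequality bounds the probability by $Cd/q^2$.

* **At least half of the $dq$ variables $\sigma_{k+i}(r+1)-\sigma_{k+i}(r)$, with $i<d$ and $r<q$, are at most $c_2$.** Here $c_2>0$ is chosen with $\mathbb P(\sigma(1)\le c_2)\le1/16$. Use Lemma 6(3) and Markov's inequality.

Outside these events, $a_m=0$ and $\sum_{i<m}\sigma_{k+i}(a_i)\ge c_2dq/2$. This exceeds $t$ if $q=\lceil C_2t^{1/3}\rceil$ with $C_2$ large. Then $m\le Ct^{2/3}$.

The events $\mathsf G_1,\mathsf G_{1+m},\mathsf G_{1+2m},\dots$ are independent. Therefore
$$\mathbb P\Big(\max_{s\le t}Y_s>1+rm\Big)\le2^{-r},\qquad r=1,2,\dots$$
The symmetry $(Y,\zeta_j)\mapsto(1-Y,-\zeta_{-j})$ gives the corresponding bound on the left. Hence $\mathbb E\max_{s\le t}Y_s^2\le Ct^{4/3}$ for $t\ge1$. This proves (4.4) and Proposition 5. ∎

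## 5. Smoothing the resolvent

The energy $\mathcal E$ directly controls the derivative of $u$ in $x$. We now use the equation to show that it also controls local changes of the environment.

Let $\Psi$ be any curve, and let $n\ge\log(1/\lambda)$ be an integer. Put
$$I=[-n,n],\qquad \bar\Psi=\frac1{2n}\int_I\Psi_y\,dy,\qquad \psi_y=\Psi_y-\bar\Psi,\qquad M=n^2\sqrt{1+\mathcal E}.$$

**Proposition 7.** *There is $G\in\mathbb D$, measurable with respect to $(\xi(\Psi_x))_{x\in\mathbb R}$, such that*
$$\|U-G\|^2+\int_I\|D_{\psi_y}G\|^2dy\le CM^2,\qquad \|G\|_4\le C\lambda^{-1},\qquad [G]\le C\lambda^{-3/2}. \tag{5.1}$$
*The constant depends only on $\sup_x|\Psi_x|$.*

*Proof.* Let
$$N=\int_I\delta_{\psi_y}D_{\psi_y}\,dy,\qquad Kh=\int_I(h,\psi_y)\psi_y\,dy.$$
The operator $N$ preserves each chaos, and is bounded and nonnegative there. We take its self-adjoint extension. The semigroup $e^{-sN}$ is the second quantisation of $e^{-sK}$. It is therefore a contraction on $L^4(\gamma)$ [J, Ch. IV], and $D_he^{-sN}=e^{-sN}D_{e^{-sK}h}$. Set
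$$G=(1+N)^{-1}U=\int_0^\infty e^{-s}e^{-sN}U\,ds.$$
Lemma 4(d) gives the last two bounds in (5.1). The measurability claim holds for $U$. It passes to $G$ because $K$ preserves the closed span of the $\Psi_x$.

Let $g=\Pi_kG$. Then $Ng=\Pi_k(U-G)$, and
$$Q:=\|Ng\|^2+\int_I\|D_{\psi_y}g\|^2dy=\langle Ng,U\rangle.$$
It suffices to prove $Q\le CM^2$, uniformly in $k$.

For $x\in I$ define
$$F(x)=\int_{-n}^xD_{\psi_y}g\,dy,\qquad N_xg=\int_{-n}^x\delta_{\psi_y}D_{\psi_y}g\,dy.$$
Since $\int_I\psi_y\,dy=0$, we have $F(\pm n)=0$. Extend $F$ by zero. By (2.3),
$$\|N_xg\|^2=\mathbb E\Big|\int_{-n}^x\psi_y\,D_{\psi_y}g\,dy\Big|^2+\iint_{[-n,x]^2}\|D_{\psi_y}D_{\psi_z}g\|^2\,dy\,dz.$$
The first term is at most $CnQ$. Taking $x=n$ shows that the double integral over $I^2$ is at most $\|Ng\|^2\le Q$. With Cauchy–Schwarz we obtain
$$\int_I\|\partial F\|^2dx\le Q,\qquad \int_I\Big(\|F\|^2+\|N_xg\|^2+\|D_{\psi_x}F(x)\|^2\Big)dx\le Cn^2Q. \tag{5.2}$$

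On $I$, formula (2.4) becomes
$$\mathcal A_\Psi F=\xi(\bar\Psi)\,\partial F+\partial\big(N_xg+D_{\psi_x}F\big).$$
Insert this in (2.6), integrate by parts, and use $\int_I\partial F\,dx=0$. The result is
$$\begin{aligned}
Q={}&\langle Ng,U-u(n)\rangle-\int_I\big\langle\partial F,\ \xi(\bar\Psi)(u-U)\big\rangle\,dx\\
&+\int_I\big\langle N_xg+D_{\psi_x}F+\tfrac12\partial F,\ \partial u\big\rangle\,dx+\int_I\langle F,\lambda u-\varphi\rangle\,dx.
\end{aligned} \tag{5.3}$$
Lemma 4 gives
$$\int_I\|\partial u\|^2dx\le4n\mathcal E,\qquad \sup_I\|u-U\|\le Cn\sqrt{\mathcal E},\qquad \int_I\|\lambda u-\varphi\|^2dx\le Cn.$$
Together with (2.5) and $n\ge\log(1/\lambda)$, it also gives
$$\int_I\|\xi(\bar\Psi)(u-U)\|^2dx\le C(n^4\mathcal E+n).$$
By (5.2), each term on the right of (5.3) is at most $CM\sqrt Q$ in absolute value. Hence $Q\le CM^2$. ∎

Put $\tilde u=\mathcal IG$. On $[0,1]$ we have $\tilde u=(1-x)G+x\,TG$, and $TU=\int_1^2u(x)\,dx$. So (5.1) and Lemma 4(a) imply
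$$\sup_x\|\tilde u-u\|+\sup_x\|\partial\tilde u\|\le CM. \tag{5.4}$$
By (2.5), for every $h\in H$,
$$\sup_x\|\xi(h)\,\partial\tilde u\|\le C|h|\sqrt n\,M. \tag{5.5}$$

## 6. Comparison of the two polymers

Assume the hypotheses of Theorem 1, and use the setting (2.2).

### 6.1 Choice of the cells

The process $a^{-1}X_{a^2t}$ is the polymer with kernel $a^2b(ax)$, whose Fourier transform is $a\hat b(p/a)$. We may therefore assume that $\hat b$ is positive and smooth near $[-2\pi,2\pi]$, and analytic there in the analytic case. Put $\beta=\hat b(0)^{1/2}$.

Take a Meyer window: an even smooth function $\eta$, supported in $[-\frac{4\pi}3,\frac{4\pi}3]$, with $\eta(0)=1$ and $\sum_k\eta(p+2\pi k)^2=1$. The usual construction from $e^{-1/x}$ gives one of Gevrey class $2$. The vectors
$$e_j(p)=e^{ipj}\,\eta(p)\,\hat b(p)^{-1/2}$$
are orthonormal in $H$, and $Se_j=e_{j+1}$. Let $\mathsf P$ be the projection on their closed span.

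Define even Schwartz functions $\kappa$ and $\nu$ by $\hat\kappa=\beta\eta\,\hat b^{-1/2}$ and $\hat\nu=\beta^{-1}\eta\,\hat b^{1/2}$. Fourier inversion and Poisson summation give
$$\beta e_j=\int\kappa(y-j)\Psi_y\,dy,\qquad \int\kappa=1, \tag{6.1}$$
$$\mathsf P\Psi_x=\beta\sum_j\nu(x-j)\,e_j,\qquad \sum_j\nu(x-j)=1. \tag{6.2}$$

Let $n=n(\lambda)$ be the least integer $n\ge\max(4,\log(1/\lambda))$ such that
$$\int_{|y|>n-2}|\kappa(y)|\,dy+\sum_{|j|\ge n}\ \sup_{|x|\le1}\big(|\nu(x-j)|+|\nu'(x-j)|\big)\le\lambda^2. \tag{6.3}$$
Rapid decay gives $n(\lambda)=\lambda^{-o(1)}$. In the analytic case, $\hat\kappa$ and $\hat\nu$ are compactly supported and of Gevrey class $2$. Then $\kappa$, $\nu$ and $\nu'$ are $O(e^{-c\sqrt{|x|}})$, so $n(\lambda)=O(\log^2(1/\lambda))$.

### 6.2 The comparison inequality

Let $\Phi=\Phi^\varepsilon$ be the curve (4.1) built from these $e_j$ and this $\beta$.

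**Proposition 8.** *With $C$ independent of $\lambda$ and $\varepsilon$,*
$$1+\mathcal E_\Psi(\lambda)\le C\,n(\lambda)^9\,\big(1+\mathcal E_{\Phi}(\lambda)\big).$$

*Proof.* Let $u,G,\tilde u,\mathcal E,M$ be the objects of Section 5 for $\Psi$. Let $v,G_1,\tilde v,\mathcal E_1,M_1$ be those for $-\Phi$. Thus
$$\mathcal E=\langle u,\xi(\Psi)\rangle_{\mathcal H},\qquad \mathcal E_1=-\langle v,\xi(\Phi)\rangle_{\mathcal H}=\mathcal E_\Phi(\lambda).$$
Put $\theta=\Psi-\Phi$.

**Step 1: derivative bounds.** We claim that
$$\|D_\theta\tilde u\|_{\mathcal H}+\int_0^1\|D_{\Phi'_x}\tilde u(x)\|\,dx\le CM, \tag{6.4}$$
$$\|D_\theta\tilde v\|_{\mathcal H}+\int_0^1\|D_{\Psi'_x}\tilde v(x)\|\,dx\le CM_1. \tag{6.5}$$
For any curve $k$ we have $D_{k_x}TG=TD_{k_{x-1}}G$. So it suffices to prove the corresponding bounds for $G$ and $G_1$, with $x$ ranging over $[-1,1]$.

Let $f_j=\beta e_j-\bar\Psi$. By (6.1), $f_j=\int\kappa(y-j)\psi_y\,dy$. Split this integral into $I$ and its complement. For $|j|\le2$, (5.1) and (6.3) give
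$$\|D_{f_j}G\|\le CM+C\lambda^2\lambda^{-3/2}\le CM.$$
For $|x|\le1$ we have
$$\theta_x=\psi_x-\sum_{|j|\le2}\chi(x-j)f_j,\qquad \Phi'_x=\sum_{|j|\le2}\chi'(x-j)f_j.$$
Now (6.4) follows from (5.1) and $\int|\chi'|\le2$.

Let $g_j=\beta e_j-\bar\Phi$. This is the value of $\Phi_y-\bar\Phi$ on $[j+\frac14,j+\frac34]$. By (5.1), $\|D_{g_j}G_1\|\le CM_1$ for $|j|<n$, and $\|D_{g_j}G_1\|\le C\lambda^{-3/2}$ for all $j$. Since $G_1$ depends only on the variables $\xi(e_j)$, we have $D_hG_1=D_{\mathsf Ph}G_1$. By (6.2),
$$\mathsf P\theta_x=\sum_j(\nu-\chi)(x-j)\,g_j,\qquad \mathsf P\Psi'_x=\sum_j\nu'(x-j)\,g_j.$$
Together with (6.3), this proves (6.5).

Combining (6.4), (6.5) and (5.5) also gives
$$\int_0^1\|\mathcal A_\Phi\tilde u\|\,dx\le C\sqrt n\,M,\qquad \int_0^1\|\mathcal A_\Psi\tilde v\|\,dx\le C\sqrt n\,M_1. \tag{6.6}$$

**Step 2: testing each equation with the other solution.** From now on all products are in $\mathcal H$. Lemma 4(b) gives
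$$\lambda\langle\tilde v,u\rangle+\tfrac12\langle\partial\tilde v,\partial u\rangle-\langle\mathcal A_\Psi\tilde v,u\rangle=\langle\tilde v,\xi(\Psi)\rangle,$$
$$\lambda\langle\tilde u,v\rangle+\tfrac12\langle\partial\tilde u,\partial v\rangle+\langle\mathcal A_\Phi\tilde u,v\rangle=-\langle\tilde u,\xi(\Phi)\rangle.$$
Write $\approx$ for equality up to an error of at most $C\sqrt n\,MM_1$, and recall that $M,M_1\ge1$.

By Lemma 4(a) and (5.4), the first two terms of each line are $\approx0$. By (5.4) and (6.6), we may replace $u$ by $\tilde u$ and $v$ by $\tilde v$ in the third terms. For the right sides, Gaussian integration by parts and (6.4)–(6.5) give
$$\langle\tilde v,\xi(\Psi)\rangle=\langle\tilde v,\xi(\Phi)\rangle+\langle D_\theta\tilde v,1\rangle\approx-\mathcal E_1,$$
$$\langle\tilde u,\xi(\Phi)\rangle=\langle\tilde u,\xi(\Psi)\rangle-\langle D_\theta\tilde u,1\rangle\approx\mathcal E.$$
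Consequently
$$\mathcal E_1-\mathcal E\approx\langle\mathcal A_\Psi\tilde v,\tilde u\rangle+\langle\mathcal A_\Phi\tilde u,\tilde v\rangle. \tag{6.7}$$

**Step 3: cancellation.** By (2.4) and integration by parts over one period,
$$\langle\mathcal A_\Psi\tilde v,\tilde u\rangle=\langle\partial\tilde v,D_\Psi\tilde u\rangle-\langle D_\Psi\tilde v,\partial\tilde u\rangle,$$
$$\langle\mathcal A_\Phi\tilde u,\tilde v\rangle=\langle\partial\tilde u,D_\Phi\tilde v\rangle-\langle D_\Phi\tilde u,\partial\tilde v\rangle.$$
These identities hold first with $\Pi_kG$ and $\Pi_kG_1$ in place of $G$ and $G_1$. They pass to the limit because $G,G_1\in\mathbb D$.

The right side of (6.7) therefore equals
$$\langle\partial\tilde v,D_\theta\tilde u\rangle-\langle D_\theta\tilde v,\partial\tilde u\rangle,$$
which is $\approx0$ by (5.4), (6.4) and (6.5). We have shown that
$$|\mathcal E-\mathcal E_1|\le Cn^{9/2}\sqrt{(1+\mathcal E)(1+\mathcal E_1)}.$$
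The proposition follows from Young's inequality. ∎

## 7. Proof of Theorem 1

Let $\varepsilon\to0$ in Proposition 8 and use Proposition 5. This gives $1+\mathcal E_\Psi(\lambda)\le Cn(\lambda)^9\lambda^{-1/3}$. By Lemma 4(c),
$$E(t)\le C\,t^{4/3}\,n(1/t)^9,\qquad t\ge e. \tag{7.1}$$
Since $n(1/t)$ is nondecreasing in $t$, the same bound holds for $\bar E(t)$. Then (3.2), with $\alpha=0$, gives
$$E(t)\ge c\,t^{4/3}\,n(1/t)^{-9/2}.$$
The estimates on $n$ in §6.1 yield both statements about $E(t)$.

It remains to prove the almost sure statement. Fix a small $\epsilon>0$. Apply (3.3) with $t=2^j$ and $R=t^{2/3-\epsilon}$. By the Borel–Cantelli lemma, almost surely $\max_{s\le2^j}|X_s|>2^{j(2/3-\epsilon)}$ for all large $j$.

For the other direction, $X$ has stationary increments and $\mathbb E\max_{s\le1}X_s^2<\infty$. Decomposing integer times into dyadic blocks and using (7.1),
$$\Big(\mathbb E\max_{s\le2^j}X_s^2\Big)^{1/2}\le C2^{j/2}+\sum_{i=0}^j2^{(j-i)/2}E(2^i)^{1/2}\le C_\epsilon\,2^{j(2/3+\epsilon)}.$$
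By Chebyshev's inequality and the Borel–Cantelli lemma, almost surely $\max_{s\le2^j}|X_s|\le2^{j(2/3+2\epsilon)}$ for all large $j$. The maximum is monotone in time and $\epsilon$ is arbitrary, so the proof is complete. ∎
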